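\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,dsfont,enumerate,hyperref}

\numberwithin{equation}{section}
\newcommand{\E}{\mathds{E}}
\newcommand{\N}{\mathds{N}}
\newcommand{\Z}{\mathds{Z}}
\newcommand{\R}{\mathds{R}}
\newcommand{\C}{\mathds{C}}
\newcommand{\T}{\mathds{T}}
\newcommand{\one}{\mathds{1}}
\newcommand{\dx}{\;\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Pointwise Convergence of Powers and the Ritt Condition}
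\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the powers of a positive contraction on $L^p$, $1<p<\infty$, satisfy the maximal inequality only if one of them is a Ritt operator. This is the converse of a theorem of Le Merdy and Xu. For Markov operators we express the condition through the motion of sets and deduce almost everywhere convergence on $L\log L$. As applications, we characterize the aperiodic random walks on locally compact groups and the Markovian spherical averages that obey the pointwise ergodic theorem. The latter settles a problem recorded by Bufetov, Klimenko and Series.
\end{abstract}

\maketitle

\section{Introduction and Preliminaries}

Let $(\Omega,\Sigma,\mu)$ be a probability space and let $P$ be a \emph{Markov operator}, i.e.\ a positive linear operator on the complex space $L^1(\Omega,\Sigma,\mu)$ that fixes $\one$ and preserves integrals. Such an operator is contractive on every $L^p$. Examples are Perron-Frobenius operators, products of conditional expectations and averaging operators of group actions. We put $\Lambda(s)\coloneqq s(1+\log^+s)$ and write $f\in L\log L$ if $\Lambda(\abs f)$ is integrable. The unit circle $\T$ carries its normalized Haar measure, and $\N=\{1,2,\dots\}$. A contraction $T$ on a complex Banach space is a \emph{Ritt operator} if $\sup_n n\norm{T^n-T^{n+1}}<\infty$. By \cite{lyubich,nagy} this is equivalent to
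\begin{align}
\label{eqn:ritt}
\sup_{\abs z>1}\abs{z-1}\,\norm{(z-T)^{-1}}<\infty .
\end{align}

For the Perron-Frobenius operator of a bimeasurable measure preserving map $\phi$, norm convergence of $(P^nf)$ can be read off from the motion of sets. Gerlach \cite{gerlach}, building on Lin \cite{lin}, showed that it holds for all $f$ exactly when the images $\phi^n(A)$ of every measurable set converge in the measure algebra, or equivalently when every tail set is invariant. The indicator of a tail set remains an indicator under all powers of $P$. So the only obstruction to convergence is a set that is transported without loss and keeps moving.

Almost everywhere convergence is less well understood. If $P$ is self-adjoint, then $(P^{2n}f)$ converges almost everywhere for $f\in L^p$, $p>1$, by Stein \cite{stein}, and for $f\in L\log L$ by Rota \cite{rota}. It may diverge for $f\in L^1$ by Ornstein \cite{ornstein}. Le Merdy and Xu \cite{lmx} proved that every positive contraction $T$ on $L^p$, $1<p<\infty$, which is a Ritt operator satisfies the \emph{dominated estimate}
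\begin{align}
\label{eqn:dominated}
\norm[\big]{\sup_n\abs{T^nf}}_p\leq C\norm f_p\qquad(f\in L^p);
\end{align}
see \cite{ccl} for applications. The matching necessary conditions known to us rest on commutative Fourier analysis. They concern convolution powers on $\Z$, by Bellow, Jones and Rosenblatt \cite{bjr} and Losert \cite{losert}, and on compact abelian groups, by Conze and Lin \cite{conzelin}. Sufficient conditions on other groups are given in \cite{jrt}.

A test case is provided by Markovian spherical averages on free groups. Bufetov \cite{bufetov} proved their pointwise convergence under a reversibility assumption. Bowen, Bufetov and Romaskevich \cite{bbr} proved mean convergence without reversibility. Whether their theorem has a pointwise counterpart is recorded as open in \cite[Sec.~1.3]{bks}.

In this article we give a setwise criterion, in the spirit of \cite{gerlach}, for dominated pointwise convergence. The relevant sets are now those which are transported with \emph{little} loss. For a Markov operator $Q$ and $m\geq2$, let $\kappa_m(Q)$ be the largest constant such that
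\[ \sum_{j\in\Z/m\Z}\norm{Q\one_{A_j}-\one_{A_{j+1}}}_1\geq\kappa_m(Q)\sum_{j\in\Z/m\Z}\mu(A_j) \]
for all pairwise disjoint sets $A_j\in\Sigma$. Thus $\kappa_m(Q)$ is small if $Q$ nearly permutes $m$ disjoint sets cyclically.

\begin{theorem}
\label{thm:main}
For a Markov operator $P$ the following conditions are equivalent.
\begin{enumerate}[(i)]
\item For some, equivalently for every, $1<p<\infty$ one has $\sup_n\abs{P^nf}\in L^p$ whenever $f\in L^p$.
\item There is $d\in\N$ such that $P^d$ is a Ritt operator on $L^2$.
\item There is $m\geq2$ such that $\inf_{n\in\N}\kappa_m(P^n)>0$.
\end{enumerate}
Suppose that they hold and put $\Sigma_d\coloneqq\{A\in\Sigma:P^d\one_A=\one_A\}$ with $d$ as in (ii). Then for all $f\in L\log L$ and $r\geq0$ the sequence $(P^{dn+r}f)_{n\in\N}$ converges almost everywhere and in $L^1$ to $\E(P^rf|\Sigma_d)$. If in addition $1$ is the only unimodular eigenvalue of $P$ on $L^2$, then $(P^nf)_{n\in\N}$ itself converges almost everywhere.
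\end{theorem}

The implication (ii) $\Rightarrow$ (i) is known from \cite{lmx,ccl}. To our knowledge the converse, the criterion (iii) and the convergence on $L\log L$ are new. The equivalence of (i) and (ii) has a version for all positive contractions on $L^p$, see Theorem \ref{thm:contraction}. A product of finitely many conditional expectations is a Ritt operator on $L^2$ \cite{delyon,ccl}, so its powers converge almost everywhere on $L\log L$. For two factors this is contained in \cite{rota}. For more factors, Delyon and Delyon \cite{delyon} treated $L^2$ and Cohen \cite{cohen} treated $L^p$ with $p>1$.

Convergence alone does not force the conditions of Theorem \ref{thm:main}. Consider the Markov chain on $\{0,1,2,\dots\}$ that moves from $k\geq1$ to $k-1$, and from $0$ to $k$ with probability proportional to $(k+1)^{-3}$. It is aperiodic and positive recurrent, so the powers of its transition operator converge everywhere on integrable functions. The point $k$ has stationary mass of order $k^{-2}$, whereas $\sup_nP^n\one_{\{k\}}=1$ on a set of mass of order $k^{-1}$. Hence (i) fails. We do not characterize undominated convergence in general, but such examples disappear in the presence of symmetry.

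\begin{theorem}
\label{thm:sweeping}
Let $P$ be a Markov operator that commutes with an ergodic group of automorphisms of $(\Omega,\Sigma,\mu)$. If the conditions of Theorem \ref{thm:main} fail, then every set $A$ in a dense $G_\delta$ subset of the measure algebra satisfies
\begin{align}
\label{eqn:sweeping}
\limsup_{n\to\infty}P^{dn}\one_A=1\quad\text{and}\quad\liminf_{n\to\infty}P^{dn}\one_A=0\quad\text{a.e., for all }d\in\N.
\end{align}
\end{theorem}

This leads to a necessary and sufficient condition for pointwise convergence of convolution powers on locally compact groups, with no assumption of commutativity or moments; see Theorem \ref{thm:convolution}.

To state the result on Markovian averages we need some notation. An \emph{action} will always mean a measure preserving Borel action on a standard probability space. Let $G$ be a countable group, $V$ a finite set and $\gamma\colon V\to G$ a map. Let $\Pi$ be an irreducible stochastic matrix on $V$ with stationary distribution $\rho$. The \emph{label} of a path $v_0,\dots,v_n$ of possible transitions is $\gamma(v_n)\cdots\gamma(v_1)$. Given an action of $G$, the \emph{Markovian averages} are
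\[ S_nf(\omega)\coloneqq\sum_{v_0,\dots,v_n}\rho(v_0)\Pi(v_0,v_1)\cdots\Pi(v_{n-1},v_n)\,f\bigl(\gamma(v_n)\cdots\gamma(v_1)\omega\bigr). \]
Fix $o\in V$ and let $H\leq G$ be generated by the labels of the loops at $o$. Let $h$ be the random label of the loop that the chain traces from $o$ until its first return. We call the chain \emph{centered} if $\E\chi(h)=0$ for every homomorphism $\chi\colon H\to\R$. If $H=G$, this just means that $\sum_v\rho(v)\chi(\gamma(v))=0$ for all $\chi$.

\begin{theorem}
\label{thm:markovian}
In this situation the following holds.
\begin{enumerate}[(a)]
\item If the chain is centered, there is $d\in\N$ such that $(S_{dn+r}f)_{n\in\N}$ converges almost everywhere and in $L^1$ for every action, every $f\in L\log L$ and every $r\geq0$.
\item If it is not centered, there are $c>0$, an ergodic action and sets $A$ of arbitrarily small measure such that $\limsup_nS_{dn}\one_A\geq c$ almost everywhere for all $d\in\N$.
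\end{enumerate}
\end{theorem}

In case (b), neither $S_{dn}\one_A$ nor $\frac1d\sum_{r<d}S_{n+r}\one_A$ converges almost everywhere once $\mu(A)<c/d$, because a limit would have integral $\mu(A)$. Corollary \ref{cor:free} shows that this happens for arbitrarily small perturbations of the uniform spherical averages on a free group, although mean convergence persists. So the question in \cite{bks} has a negative answer in general, and drift is the only obstruction.

\section{Lower Bounds and Dominated Estimates}
\label{sec:dominated}

In this section $1<p<\infty$ and $T$ is a positive contraction on the complex $L^p$-space of a $\sigma$-finite measure. For $\lambda\in\T$ we put
\[ a(\lambda)\coloneqq\inf\{\norm{Tf-\lambda f}:\norm f=1\}. \]
A spectral value of $T$ on $\T$ is a boundary point of the spectrum and hence an approximate eigenvalue. So if $a(\lambda)>0$, then $\lambda-T$ is invertible and $\norm{(\lambda-T)^{-1}}=1/a(\lambda)$.

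We exploit that a contraction has little room to exceed a lower bound. The next two lemmas are quantitative forms of the classical cyclicity of the peripheral spectrum \cite[Sec.~V.4]{schaefer}. For $\phi\in C^2(\T)$ we write $\Phi(w)\coloneqq\abs w\phi(w/\abs w)$ and $\Phi(0)\coloneqq0$. This function is Lipschitz continuous on $\C$.

\begin{lemma}
\label{lem:lowerbound}
Let $\phi\in C^2(\T)$ and $\eps>0$. There is $\delta>0$ such that for every positive contraction $Q$ on $L^p$, every $\zeta\in\T$ and every unit vector $f$,
\[ \norm{Qf-\zeta f}\leq\delta\quad\Longrightarrow\quad\norm{Q\Phi(f)-\Phi(\zeta f)}\leq\eps. \]
\end{lemma}
\begin{proof}
We may assume that $\phi$ is real. A function $re^{i\theta}\mapsto r\psi(\theta)$ with $\psi+\psi''\geq0$ is convex. Hence, for large $K$, both functions $\Psi_\pm(w)\coloneqq K\abs w\pm\Phi(w)$ are convex and positively homogeneous. Each of them is therefore a supremum of countably many $\R$-linear functionals, and positivity of $Q$ yields the lower bounds $Q\Psi_\pm(f)\geq\Psi_\pm(Qf)$. Together they say that
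\[ \abs{Q\Phi(f)-\Phi(Qf)}\leq K\bigl(Q\abs f-\abs{Qf}\bigr). \]
Since $(s-t)^p\leq s^p-t^p$ for $s\geq t\geq0$, we get for $\delta<1$
\[ \norm{Q\Phi(f)-\Phi(Qf)}^p\leq K^p\bigl(1-\norm{Qf}^p\bigr)\leq K^p\bigl(1-(1-\delta)^p\bigr). \]
The claim now follows from the Lipschitz continuity of $\Phi$.
\end{proof}

\begin{lemma}
\label{lem:cyclic}
For every $k\in\N$ there is $C_k$ such that $a(\lambda^k)\leq C_k\,a(\lambda)$ for all $\lambda\in\T$.
\end{lemma}
\begin{proof}
Take $\delta$ from Lemma \ref{lem:lowerbound} for $\phi(z)=z^k$ and $\eps=1/2$. We show that $a(\lambda^k)\leq8\alpha/\delta$ whenever $\alpha>a(\lambda)$. Since $a\leq2$, we may assume that $\alpha\leq\delta$. Then $N\coloneqq\lfloor\delta/\alpha\rfloor\geq\delta/(2\alpha)$.

Choose a unit vector $f$ with $\norm{Tf-\lambda f}\leq\alpha$. For $n\leq N$ we have $\norm{T^nf-\lambda^nf}\leq\delta$. Hence the unit vector $g\coloneqq\Phi(f)$ satisfies $\norm{T^ng-\lambda^{kn}g}\leq1/2$. The average $u\coloneqq\frac1N\sum_{n=0}^{N-1}\lambda^{-kn}T^ng$ thus has norm at least $1/2$, and $\norm{Tu-\lambda^ku}\leq2/N$ by telescoping. So $a(\lambda^k)\leq4/N\leq8\alpha/\delta$.
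\end{proof}

Condition (ii) in the next theorem is a discrete form of Kato's criterion for analytic semigroups \cite{kato}.

\begin{theorem}
\label{thm:contraction}
For a positive contraction $T$ on $L^p$ the following conditions are equivalent.
\begin{enumerate}[(i)]
\item $\sup_n\abs{T^nf}\in L^p$ for every $f\in L^p$.
\item There are $m\geq2$ and $\eta>0$ such that $\norm{T^nf-e^{2\pi i/m}f}\geq\eta\norm f$ for all $n\in\N$ and $f\in L^p$.
\item There are $c,\theta_0>0$ such that $a(e^{i\theta})\geq c\abs\theta$ whenever $\abs\theta\leq\theta_0$.
\item There is $d\in\N$ such that $T^d$ is a Ritt operator.
\end{enumerate}
The integer $d$ in (iv) can be chosen to depend only on $\theta_0$.
\end{theorem}
\begin{proof}
(i) $\Rightarrow$ (ii): By the closed graph theorem, \eqref{eqn:dominated} holds with some $C\geq1$. Fix an integer $m>C^p$ and put $\zeta\coloneqq e^{2\pi i/m}$. Choose $0\leq\phi\in C^2(\T)$ with $\norm\phi_{L^p(\T)}=1$ such that the functions $z\mapsto\phi(\zeta^jz)$, $1\leq j\leq m$, have disjoint supports. Take $\eps>0$ with $C+m\eps<m^{1/p}$ and let $\delta$ be given by Lemma \ref{lem:lowerbound}.

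Suppose that $\norm{T^nf-\zeta f}\leq\delta/m$ for some $n$ and some unit vector $f$. Then $\norm{T^{jn}(zf)-\zeta^jzf}\leq\delta$ for all $z\in\T$ and $1\leq j\leq m$, and therefore
\[ \norm[\Big]{\max_{1\leq j\leq m}\Phi(\zeta^jzf)}\leq\norm[\Big]{\max_{1\leq j\leq m}T^{jn}\Phi(zf)}+m\eps\leq C\norm{\Phi(zf)}+m\eps. \]
We take the $L^p(\T)$-norm with respect to $z$. By Fubini's theorem this gives $m^{1/p}\leq C+m\eps$, a contradiction. So (ii) holds with $\eta=\delta/m$.

(ii) $\Rightarrow$ (iii): Let $0<\abs\theta\leq\min\{1,\eta/2\}$. There is $1\leq n\leq8/\abs\theta$ with $\abs{e^{in\theta}-e^{2\pi i/m}}\leq\abs\theta$. Every unit vector $f$ then satisfies
\[ \eta/2\leq\norm{T^nf-e^{in\theta}f}\leq n\norm{Tf-e^{i\theta}f}. \]
Hence $a(e^{i\theta})\geq\eta\abs\theta/16$.

(iii) $\Rightarrow$ (iv): Let $D\coloneqq\lceil2\pi/\theta_0\rceil$ and $d\coloneqq D!$. Given $\lambda\in\T$, Dirichlet's approximation theorem provides $1\leq k\leq D$ such that $\lambda^k=e^{i\theta}$ with $\abs\theta\leq\theta_0$. By Lemma \ref{lem:cyclic},
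\[ \abs{1-\lambda^d}\leq d\abs\theta\leq\frac dc\,a(\lambda^k)\leq C'a(\lambda), \]
where $C'$ does not depend on $\lambda$. For $w\in\T\setminus\{1\}$ the partial fraction expansion
\[ (w-T^d)^{-1}=\frac1d\sum_{\lambda^d=w}\lambda^{1-d}(\lambda-T)^{-1} \]
now shows that $\norm{(w-T^d)^{-1}}\leq C'/\abs{1-w}$. Finally, let $z=sw$ with $s>1$ and $w\in\T$, and let $\norm f=1$. Then $\norm{(z-T^d)f}$ is at least $s-1$ and at least $\abs{1-w}/C'-(s-1)$. Hence $\abs{z-1}\leq(1+2C')\norm{(z-T^d)f}$, which is \eqref{eqn:ritt} for $T^d$.

(iv) $\Rightarrow$ (i): Apply the theorem of Le Merdy and Xu quoted at \eqref{eqn:dominated} to $T^d$ and the functions $f,Tf,\dots,T^{d-1}f$.
\end{proof}

\section{Convergence of Powers}
\label{sec:powers}

We return to a probability space and prepare the proof of Theorem \ref{thm:main} by several lemmas. The first one turns approximate eigenfunctions into sets. It uses the rounding by random sectors known from Cheeger inequalities for magnetic Laplacians \cite{llpp}.

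\begin{lemma}
\label{lem:rounding}
Let $Q$ be a Markov operator, $m\geq2$ and $\zeta=e^{2\pi i/m}$. Then $\kappa_m(Q)\leq6m\norm{Qf-\zeta f}_2^{1/2}$ for every unit vector $f\in L^2$.
\end{lemma}
\begin{proof}
By density we may assume that $f$ takes finitely many values. Put $\delta\coloneqq\norm{Qf-\zeta f}_2$. Let $(X,Y)$ be a random pair that equals $(x,y)$ with probability $\int\one_{\{f=x\}}Q\one_{\{f=y\}}\dx\mu$. Both $X$ and $Y$ have the distribution of $f$, and
\[ \E\abs{Y-\zeta X}^2=2-2\re\langle Qf,\zeta f\rangle\leq2\delta. \]
For $t>0$ and $z\in\T$ let $E(t,z)\coloneqq\{w\in\C:\abs w^2>t,\ \arg(zw)\in[0,2\pi/m)\}$. The sets $A_j\coloneqq\{f\in E(t,\zeta^jz)\}$, $j\in\Z/m\Z$, form a partition of $\{\abs f^2>t\}$. Since $0\leq Q\one_{A_j}\leq1$, we have
\[ \norm{Q\one_{A_j}-\one_{A_{j+1}}}_1=\E\abs[\big]{\one_{E(t,\zeta^jz)}(Y)-\one_{E(t,\zeta^jz)}(\zeta X)}. \]
Let $x,y\in\C$ with $\abs x\leq\abs y$ enclose the angle $\vartheta\in[0,\pi]$. Then $\abs{x-y}\geq2\abs x\vartheta/\pi$, and so
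\[ \int_\T\int_0^\infty\abs[\big]{\one_{E(t,z)}(x)-\one_{E(t,z)}(y)}\dx t\dx z\leq\abs y^2-\abs x^2+\abs x^2\frac\vartheta\pi\leq2\abs{x-y}(\abs x+\abs y). \]
By the Cauchy-Schwarz inequality, the integral of $\sum_j\norm{Q\one_{A_j}-\one_{A_{j+1}}}_1$ over $t$ and $z$ is thus at most $4m\sqrt{2\delta}\leq6m\sqrt\delta$. The integral of $\sum_j\mu(A_j)$ equals $\norm f_2^2=1$.
\end{proof}

\begin{lemma}
\label{lem:cycles}
Let $P$ be a Markov operator such that $\inf_n\kappa_m(P^n)=0$ for all $m\geq2$. Then for all $K>0$ and $0<c<1$ there is $B\in\Sigma$ with
\[ \mu\bigl(\{\sup_nP^n\one_B>c\}\bigr)>K\mu(B). \]
\end{lemma}
\begin{proof}
Let $m>\max\{1,2K\}$ and $\eps\coloneqq(1-c)/(2m)$. There are $n$ and disjoint sets $A_j$ with union $U$ such that $\sum_j\norm{P^n\one_{A_j}-\one_{A_{j+1}}}_1<\eps\mu(U)$. After a cyclic relabeling, $B\coloneqq A_0$ has measure at most $\mu(U)/m$. For $1\leq j\leq m$ we have $\norm{P^{jn}\one_B-\one_{A_j}}_1\leq\eps\mu(U)$. Hence $P^{jn}\one_B>c$ on $A_j$ outside a set of measure at most $\mu(U)/(2m)$. It follows that $\sup_nP^n\one_B>c$ on a set of measure at least $\mu(U)/2>K\mu(B)$.
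\end{proof}

The next estimate comes from Stein's square function method and is contained in \cite{lmx} for each fixed $r$. We include a proof because we need the dependence on $r$.

\begin{lemma}
\label{lem:differences}
Let $P$ be a contraction on $L^2$ that is a Ritt operator, and let $\Delta\coloneqq I-P$. There is $C_0\geq1$ such that
\[ \norm[\big]{\sup_nn^r\abs{\Delta^rP^ng}}_2\leq(C_0r)^r\norm g_2\quad\text{for all }r\in\N\text{ and }g\in L^2. \]
\end{lemma}
\begin{proof}
Choose $K\geq1$ with $\norm{\Delta P^n}\leq K/(n+1)$ for $n\geq0$. Then for $j,n\in\N$
\begin{align}
\label{eqn:higher}
\norm{n^j\Delta^jP^n}\leq n^j\norm{\Delta P^{\lfloor n/j\rfloor}}^j\leq(Kj)^j.
\end{align}
The function $\psi_n(z)\coloneqq n(1-z)\bigl(1+n(1-z)\bigr)^{-2}$ is holomorphic near the closed unit disc. On this disc $\abs{\psi_n(z)}\leq ns/(1+n^2s^2)$ with $s=\abs{1-z}$, so $\sum_n\abs{\psi_n}^2/n$ is bounded by a constant $C_1$. Sz.-Nagy's unitary dilation theorem and the spectral theorem give $\sum_n\norm{\psi_n(P)g}_2^2/n\leq C_1\norm g_2^2$. Now
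\[ u_{r,n}\coloneqq n^r\Delta^rP^ng=(n\Delta)^{r-1}(I+n\Delta)^2P^n\,\psi_n(P)g, \]
and \eqref{eqn:higher} yields $\sum_n\norm{u_{r,n}}_2^2/n\leq(C_2r)^{2r}\norm g_2^2$ with $C_2$ independent of $r$. Finally, $\Delta^rP^ng=\sum_{k\geq n}k^{-r-1}u_{r+1,k}$, where the series converges absolutely in $L^2$ by \eqref{eqn:higher}. As $\sum_{k\geq n}k^{-2r-1}\leq2n^{-2r}$, the Cauchy-Schwarz inequality shows that
\[ \sup_n\abs{u_{r,n}}^2\leq2\sum_{k\in\N}\abs{u_{r+1,k}}^2/k. \]
It remains to integrate and to use $(r+1)^{r+1}\leq e(2r)^r$.
\end{proof}

We combine this with an inequality for scalar sequences. The binomial splitting in its proof is familiar from the construction of Daubechies' wavelets \cite{daubechies}. We write $(\nabla x)_k\coloneqq x_k-x_{k+1}$.

\begin{lemma}
\label{lem:scalar}
Let $(x_k)_{k\geq0}$ be a complex sequence, $n,r\in\N$ and $0<\eps\leq1/4$. Then
\[ \abs{x_n}\leq\frac{2r}{\eps n}\sum_{k=0}^{2n-1}\abs{x_k}+\Bigl(\frac{16\eps}r\Bigr)^r\sup_{k\in\N}k^r\abs{(\nabla^rx)_k}. \]
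\end{lemma}
\begin{proof}
Let $\ell\coloneqq\lfloor\eps n/r\rfloor$ and $F(z)\coloneqq(\ell+1)^{-2}\sum_{i,j=0}^\ell z^{i-j}$. On $\T$ we have $0\leq F\leq1$, and $\int_\T F=1/(\ell+1)\leq r/(\eps n)$. Split $1=W_1+W_2$ with
\[ W_1\coloneqq\sum_{j=r+1}^{2r}\binom{2r}jF^j(1-F)^{2r-j},\qquad W_2\coloneqq\sum_{j=0}^r\binom{2r}jF^j(1-F)^{2r-j}. \]
Markov's inequality for the binomial distribution gives $0\leq W_1\leq2F$ on $\T$. So every coefficient of $W_1$ has modulus at most $2r/(\eps n)$.

Since $F$ is a convex combination of the monomials $z^k$ with $\abs k\leq\ell$, we can write $1-F=(1-z)F_1$, where the coefficients of the Laurent polynomial $F_1$ have $\ell^1$-norm at most $\ell$. Hence $W_2=(1-z)^rW_3$, and the coefficients of $W_3$ have $\ell^1$-norm at most $\ell^r4^r2^r\leq(8\eps n/r)^r$.

All exponents in $W_1$ and $W_3$ have modulus at most $2r\ell\leq n/2$. Thus $z^nW_1$ and $z^nW_3$ only involve exponents $k\in[n/2,3n/2]$. The claim follows by applying the linear functional $z^k\mapsto x_k$ to the identity $z^n=z^nW_1+(1-z)^rz^nW_3$.
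\end{proof}

\begin{proposition}
\label{prop:LlogL}
Let $P$ be a Markov operator that is a Ritt operator on $L^2$. There is $C$ such that for all $f\in L\log L$ and $t>0$
\[ \mu\bigl(\{\sup_n\abs{P^nf}>t\}\bigr)\leq C\int_\Omega\Lambda(\abs f/t)\dx\mu. \]
\end{proposition}
\begin{proof}
We may assume that $t=1$. Write $f=\sum_{r\in\N}f_r$, where $f_1\coloneqq f\one_{\{\abs f\leq e\}}$ and $f_r\coloneqq f\one_{\{e^{r-1}<\abs f\leq e^r\}}$ for $r\geq2$. Then $\sum_rr\abs{f_r}\leq\Lambda(\abs f)$ and $\norm{f_r}_2^2\leq e^r\norm f_1$.

Let $\eps\coloneqq1/(16eC_0)$ with $C_0$ from Lemma \ref{lem:differences}. For each $r$ we apply Lemma \ref{lem:scalar}, with this value of $r$, to $x_k=P^kf_r(\omega)$. Summing over $r$ we obtain
\[ \abs{P^nf}\leq\frac4\eps\cdot\frac1{2n}\sum_{k=0}^{2n-1}P^k\Lambda(\abs f)+\sum_{r\in\N}N_r, \]
where $N_r\coloneqq(16\eps/r)^r\sup_kk^r\abs{\Delta^rP^kf_r}$ does not depend on $n$. By Hopf's maximal ergodic inequality \cite[Sec.~1.6]{krengel}, the supremum over $n$ of the first term exceeds $1/2$ on a set of measure at most $(8/\eps)\int\Lambda(\abs f)\dx\mu$. By Lemma \ref{lem:differences},
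\[ \norm[\Big]{\sum_rN_r}_2\leq\sum_re^{-r}\norm{f_r}_2\leq2\norm f_1^{1/2}. \]
So the second term exceeds $1/2$ on a set of measure at most $16\norm f_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) $\Rightarrow$ (iii): If (i) holds for some $p$, then $P$ satisfies \eqref{eqn:dominated}. Hence $\mu(\{\sup_nP^n\one_B>1/2\})\leq(2C)^p\mu(B)$ for all $B\in\Sigma$, and (iii) follows from Lemma \ref{lem:cycles}.

(iii) $\Rightarrow$ (ii): By Lemma \ref{lem:rounding}, condition (ii) of Theorem \ref{thm:contraction} holds on $L^2$.

(ii) $\Rightarrow$ (i): Let $1<p<\infty$ be arbitrary and $f\in L^p$. As $P$ is contractive on $L^\infty$, Proposition \ref{prop:LlogL} for $P^d$ and $f\one_{\{\abs f>t\}}$ gives
\[ \mu\bigl(\{\sup_n\abs{P^{dn}f}>2t\}\bigr)\leq C\int_{\{\abs f>t\}}\Lambda(\abs f/t)\dx\mu. \]
Integration against $t^{p-1}\dx t$ shows that $\sup_n\abs{P^{dn}f}\in L^p$. The same applies to $P^rf$ for $r<d$, which proves (i).

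It remains to prove convergence. If $g=(I-P^d)u$ with $u\in L^2$, then $\sum_n\norm{P^{dn}g}_2^2<\infty$ and so $P^{dn}g\to0$ almost everywhere. Hence $P^{dn}g\to\E(g|\Sigma_d)$ almost everywhere and in $L^1$ for all $g$ in
\[ \ker(I-P^d)+(I-P^d)L^2=L^2(\Omega,\Sigma_d,\mu)+(I-P^d)L^2. \]
This subspace is dense in $L^2$ by the mean ergodic theorem. Given $f\in L\log L$ and $t>0$, it contains functions $g$ for which $\int\Lambda(\abs{f-g}/t)\dx\mu$ is arbitrarily small: truncate $f$, approximate in $L^2$ and use $\Lambda(s)\leq s+s^2$. By Proposition \ref{prop:LlogL}, the sequence $(P^{dn}f)$ is therefore Cauchy almost everywhere, and it converges in $L^1$ to $\E(f|\Sigma_d)$. Since $\Lambda$ is convex, $P^rf\in L\log L$, so we may replace $f$ with $P^rf$.

If $1$ is the only unimodular eigenvalue, then $\ker(I-P^d)=\ker(I-P)$. In this case the limit equals $\E(f|\Sigma_1)$ for every $r$.
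\end{proof}

For Theorem \ref{thm:sweeping} we spread the sets from Lemma \ref{lem:cycles} over the whole space. This is the covering argument of Sawyer \cite{sawyer}.

\begin{lemma}
\label{lem:covering}
Let $(Q_n)_{n\in\N}$ be Markov operators that commute with an ergodic group of automorphisms, and let $0<c\leq1$. Assume that for all $k\in\N$, $K>0$ and $0<c'<c$ there is $B\in\Sigma$ with $\mu(\{\sup_nQ_{kn}\one_B>c'\})>K\mu(B)$. Then there are sets $A$ of arbitrarily small measure such that $\limsup_nQ_{dn}\one_A\geq c$ almost everywhere for all $d\in\N$.
\end{lemma}
\begin{proof}
Fix $k$ and put $c_k\coloneqq(1-2^{-k})c$. Choose $B$ such that $U\coloneqq\{\sup_nQ_{k!\,n}\one_B>c_k\}$ satisfies $\mu(U)>2^{k+1}k\,\mu(B)$. By ergodicity, the element of least $L^2$-norm in the closed convex hull of the translates of $\one_U$ is the constant $\mu(U)$. So for each $W\in\Sigma$ the group contains an automorphism $R$ with $\mu(W\setminus RU)\leq e^{-\mu(U)}\mu(W)$.

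Using this $N\coloneqq\lceil k/\mu(U)\rceil$ times, we find $R_1,\dots,R_N$ with $\mu(\bigcup_iR_iU)\geq1-e^{-k}$. The set $B_k\coloneqq\bigcup_iR_iB$ has measure at most $2^{-k}$, and $\sup_nQ_{k!\,n}\one_{B_k}>c_k$ on $\bigcup_iR_iU$. By the Borel-Cantelli lemma, each of the sets $A=\bigcup_{k\geq k_0}B_k$ has the asserted property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sweeping}]
No power of $P$ is a Ritt operator, so the conditions of Theorem \ref{thm:main} also fail for every $P^k$. By Lemma \ref{lem:cycles}, Lemma \ref{lem:covering} applies with $Q_n=P^n$ and $c=1$.

We conclude with the category argument of del Junco and Rosenblatt \cite{djr}. Let $\mathcal A$ consist of the sets that satisfy the first identity in \eqref{eqn:sweeping} for all $d$. This class contains sets of arbitrarily small measure and is closed under supersets, so it is dense in the measure algebra. It is the intersection over $d,N\in\N$ of the open sets
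\[ \Bigl\{A:\int_\Omega\sup_{n\geq N}P^{dn}\one_A\dx\mu>1-1/N\Bigr\}. \]
Taking complements is an isometry of the measure algebra. By Baire's theorem, the sets $A$ with $A\in\mathcal A$ and $\Omega\setminus A\in\mathcal A$ thus form a dense $G_\delta$, and they satisfy \eqref{eqn:sweeping}.
\end{proof}

\section{Convergence of Group Averages}
\label{sec:groups}

We begin with convolution powers. Let $G$ be a second countable locally compact group and $\nu$ a Borel probability measure on $G$. We call $\nu$ \emph{aperiodic} if its support generates a dense subgroup and lies in no coset of a proper closed normal subgroup. Every action defines the Markov operator $Pf(\omega)\coloneqq\int f(g^{-1}\omega)\dx\nu(g)$. For a finite signed measure $\sigma$ on $G$, let $\norm\sigma_*$ be the supremum of $\norm{\pi(\sigma)}$ over all continuous unitary representations $\pi$ on separable Hilbert spaces.

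\begin{theorem}
\label{thm:convolution}
Let $\nu$ be aperiodic. If
\begin{align}
\label{eqn:universal}
\sup_nn\norm{\nu^{*dn}-\nu^{*d(n+1)}}_*<\infty\quad\text{for some }d\in\N,
\end{align}
then $(P^nf)_{n\in\N}$ converges almost everywhere for every action and every $f\in L\log L$. Otherwise there are an ergodic action and a set $A$ that satisfies \eqref{eqn:sweeping}. For compact $G$ one can take the action on $G$ by left translation.
\end{theorem}
\begin{proof}
Under \eqref{eqn:universal}, $P^d$ is a Ritt operator on $L^2$. Let $Pf=\lambda f$ with $0\neq f\in L^2$ and $\lambda\in\T$. By strict convexity, $f\circ g^{-1}=\lambda f$ for all $g$ in the support of $\nu$. So $G$ acts on $\C f$ by a continuous character that equals $\lambda$ on this support. By aperiodicity $\lambda=1$, and Theorem \ref{thm:main} gives convergence.

If \eqref{eqn:universal} fails, a countable direct sum yields a representation $\pi$ such that no power of $\pi(\nu)$ is a Ritt operator. By the Gaussian construction \cite[App.~A.7]{bhv}, $\pi$ is contained in the Koopman representation of an action on some space $\Omega_0$. It is then also contained in that of the diagonal action on $\Omega_0^\Z$. This action commutes with the shift, which is ergodic, so Theorem \ref{thm:sweeping} provides a set $A$ with \eqref{eqn:sweeping}. The same set works for almost every ergodic component of the $G$-action.

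If $G$ is compact, the regular representation realizes the norm $\norm\cdot_*$ by the Peter-Weyl theorem. We may then apply Theorem \ref{thm:sweeping} on $G$ itself, using the right translations.
\end{proof}

We turn to the setting of Theorem \ref{thm:markovian}. Following \cite{bufetov}, we use the Markov operator
\[ PF(v,\omega)\coloneqq\sum_{w\in V}\Pi(v,w)F(w,\gamma(w)\omega) \]
on $(V\times\Omega,\rho\otimes\mu)$, for which
\begin{align}
\label{eqn:SviaP}
S_nf=\sum_{v\in V}\rho(v)\,P^n(\one\otimes f)(v,\cdot\,).
\end{align}
An \emph{edge} is a pair $(v,w)$ with $q_{vw}\coloneqq\rho(v)\Pi(v,w)>0$. The expected number of traversals of $(v,w)$ by the first return loop at $o$ is $q_{vw}/\rho(o)$.

For each $v$ let $t_v$ be the label of a fixed path from $o$ to $v$, with $t_o=1$. For an edge $(v,w)$ put $h_{vw}\coloneqq t_w^{-1}\gamma(w)t_v$. Appending a path from $w$ to $o$ exhibits $h_{vw}$ as a quotient of two loop labels, so $h_{vw}\in H$. Conversely, the label of a loop is the product of the $h_{vw}$ along its edges. Hence $H$ is finitely generated, and every homomorphism $\chi\colon H\to\R$ satisfies
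\begin{align}
\label{eqn:drift}
\rho(o)\,\E\chi(h)=\sum_{(v,w)}q_{vw}\chi(h_{vw}).
\end{align}

That a decomposition into cycles yields a sector condition is a standard tool for centered random walks, see \cite{mathieu}. We need the following version.

\begin{lemma}
\label{lem:sector}
If the chain is centered, there is $C$ such that for every action and all $F\in L^2(V\times\Omega)$
\[ \abs{\im\langle PF,F\rangle}\leq C\re\langle F-PF,F\rangle. \]
\end{lemma}
\begin{proof}
By a \emph{circuit} we mean a closed walk at $o$ that may traverse edges in either direction. Its label is formed as before, except that a backward traversal of $(v,w)$ contributes the factor $\gamma(w)^{-1}$. The labels of circuits form a group containing $H$. For a circuit $\sigma$, let $[\sigma]$ be the vector of its signed numbers of traversals of the edges.

Let $\xi$ be a linear functional that vanishes on $[\sigma]$ whenever $\sigma$ has trivial label. Sending the label of any circuit $\sigma$ to $\xi([\sigma])$ then defines a homomorphism $\chi$, and $\xi(q)=\rho(o)\E\chi(h)=0$. By duality, $q=(q_{vw})$ is a finite real linear combination of vectors $[\sigma]$ of circuits with trivial label. We fix such a combination.

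Write $F_v\coloneqq F(v,\cdot\,)$, and let $\beta$ be the linear functional with value $\im\langle F_w\circ\gamma(w),F_v\rangle$ on the edge $(v,w)$. Then $\beta(q)=\im\langle PF,F\rangle$ and
\[ \mathcal E\coloneqq\sum_{(v,w)}q_{vw}\norm{F_w\circ\gamma(w)-F_v}_2^2=2\re\langle F-PF,F\rangle. \]
Consider a circuit $\sigma$ with vertices $v_0,\dots,v_\ell$ and trivial label. Let $g_i$ be the label of its first $i$ steps and $x_i\coloneqq F_{v_i}\circ g_i$. Then $x_\ell=x_0$, so telescoping gives
\[ \beta([\sigma])=\sum_{i=1}^\ell\im\langle x_i,x_{i-1}\rangle=\sum_{i=1}^\ell\im\langle x_i-x_0,x_{i-1}-x_0\rangle. \]
Let $q_0$ be the least of the numbers $q_{vw}$ over all edges. Since $\norm{x_i-x_{i-1}}_2^2\leq\mathcal E/q_0$, we get $\abs{\beta([\sigma])}\leq\ell^3\mathcal E/q_0$. The claim follows by linearity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:markovian}]
(a): Let $F$ be a unit vector and $s\coloneqq\norm{PF-e^{i\theta}F}_2$. Then $\abs{\langle PF,F\rangle-e^{i\theta}}\leq s$, so Lemma \ref{lem:sector} gives
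\[ \abs{\sin\theta}-s\leq C(1-\cos\theta+s). \]
Thus condition (iii) of Theorem \ref{thm:contraction} holds with constants independent of the action. Hence $P^d$ is a Ritt operator on $L^2$ for some $d$ that is also independent of the action. The assertion follows from Theorem \ref{thm:main} and \eqref{eqn:SviaP}.

(b): As $H$ is finitely generated, there is a homomorphism $\chi\colon H\to\Z$ for which the right-hand side $b$ of \eqref{eqn:drift} is positive. Along the chain, the sums $Z_n\coloneqq\sum_{i=1}^n\chi(h_{v_{i-1}v_i})$ satisfy $Z_n/n\to b$ almost surely, for every initial state.

Fix $\alpha\in\T$ of infinite order and let
\[ \Omega_0\coloneqq\{\omega\in\T^G:\omega(yx)=\alpha^{\chi(y)}\omega(x)\text{ for all }y\in H,\ x\in G\}. \]
This is a coset of the compact group $\T^{H\backslash G}$. The action $(g\omega)(x)\coloneqq\omega(xg)$ preserves its Haar measure. The unimodular function $u(v,\omega)\coloneqq\omega(t_v^{-1})$ satisfies $u(w,\gamma(w)\omega)=\alpha^{\chi(h_{vw})}u(v,\omega)$ for every edge $(v,w)$. Therefore
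\[ P^n(u^k)(v,\omega)=u(v,\omega)^k\,\E\bigl(\alpha^{kZ_n}\,\big|\,v_0=v\bigr). \]
Given $m\geq2$, choose $k$ such that $\alpha^k=e^{i\theta}$ with $\theta>0$ small, and put $n\coloneqq\lceil2\pi/(mb\theta)\rceil$. As $\theta\to0$ we have $\theta Z_n\to2\pi/m$, and so $\norm{P^n(u^k)-e^{2\pi i/m}u^k}_2\to0$. By Theorem \ref{thm:contraction}, no power of $P$ is a Ritt operator. This remains true for the diagonal action on $\Omega\coloneqq\Omega_0^\Z$, which we use from now on.

Let $k\in\N$ and $K>0$. Theorem \ref{thm:main} and Lemma \ref{lem:cycles}, applied to $P^k$, provide $B'\subseteq V\times\Omega$ such that
\[ (\rho\otimes\mu)\bigl(\{\sup_nP^{kn}\one_{B'}>1/2\}\bigr)>K(\rho\otimes\mu)(B'). \]
Let $B$ be the projection of $B'$ to $\Omega$ and $\rho_0\coloneqq\min_v\rho(v)$. Then $(\rho\otimes\mu)(B')\geq\rho_0\mu(B)$, and \eqref{eqn:SviaP} gives $S_n\one_B\geq\rho_0P^n\one_{B'}(v,\cdot\,)$ for every $v$. Hence
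\[ \mu\bigl(\{\sup_nS_{kn}\one_B>\rho_0/2\}\bigr)>K\rho_0\,\mu(B). \]
The operators $S_n$ commute with the shift, so Lemma \ref{lem:covering} applies with $c\coloneqq\rho_0/2$. It yields sets $A_j$ with $\mu(A_j)\leq2^{-j}$ such that $\limsup_nS_{dn}\one_{A_j}\geq c$ almost everywhere for all $d$ and $j$. In almost every ergodic component these inequalities persist and the measures of the sets $A_j$ tend to zero.
\end{proof}

We close with the classical case. Let $G$ be free of finite rank at least two, let $V$ consist of the free generators and their inverses, and let $\gamma(v)=v$. Assume that $\Pi(v,w)>0$ exactly when $w\neq v^{-1}$, so that $S_n$ is a weighted average over the sphere of radius $n$. The pointwise theorem of \cite{bufetov} requires both $\rho(v)=\rho(v^{-1})$ and $\rho(v)\Pi(v,w)=\rho(w)\Pi(w^{-1},v^{-1})$ for all $v,w$. It turns out that the first requirement is necessary and the second is superfluous. Mean convergence is the subject of \cite{bbr}, and we include its short proof in this case.

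\begin{corollary}
\label{cor:free}
Let $\Sigma_{\mathrm{ev}}$ be the $\sigma$-algebra of sets that are invariant under all words of even length. Then $S_{2n}f\to\E(f|\Sigma_{\mathrm{ev}})$ in $L^1$ for every action and every $f\in L^1$. If $\rho(v)=\rho(v^{-1})$ for all $v\in V$, the convergence holds almost everywhere for $f\in L\log L$. Otherwise almost everywhere convergence fails for an indicator function in some ergodic action.
\end{corollary}
\begin{proof}
For $\lambda\in\T$ and a unit vector $F$ we have
\[ \sum_{(v,w)}q_{vw}\norm{F_w\circ w-\lambda F_v}_2^2=2-2\re\langle PF,\lambda F\rangle\leq2\norm{PF-\lambda F}_2. \]
Let $F$ run through an approximate eigenvector for $\lambda$. Any two states have a common successor, so $F_v-F_o\to0$ for all $v$. Hence $F_o\circ w-\lambda F_o\to0$ for all $w$. Using both $w$ and $w^{-1}$ gives $\lambda^2=1$. Thus $1$ is the only unimodular spectral value of $P^2$, and $\norm{P^{2n}(I-P^2)}\to0$ by the Katznelson-Tzafriri theorem \cite{kt}. It follows that $P^{2n}$ converges strongly to the orthogonal projection onto $\ker(I-P^2)$. By the same computation for eigenvectors, this kernel consists of the functions $\one\otimes f$ with $f\in L^2(\Omega,\Sigma_{\mathrm{ev}},\mu)$. Mean convergence follows from \eqref{eqn:SviaP} and density.

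The elements $o$ and $ow$, $w\neq o^{-1}$, are labels of loops, so $H=G$. Hence the chain is centered if and only if $\rho(v)=\rho(v^{-1})$ for all $v$. The remaining assertions follow from Theorem \ref{thm:markovian}, the limits along the residue classes being identified by mean convergence.
\end{proof}

The second case occurs arbitrarily close to the uniform matrix. Indeed, join that matrix by a segment to one with the same possible transitions and $\rho(o)>1/2$. Along this segment $\rho(o)-\rho(o^{-1})$ is a non-zero rational function, so it has only finitely many zeros.

\end{document}
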